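\documentclass[a4paper,12pt]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{constr}[thm]{Construction}
\newtheorem{notation}[thm]{Notation}

\newcommand{\Aff}{\mathbf A}
\newcommand{\one}{\mathbf 1}
\newcommand{\He}{H^{eu}_{\bullet}}
\newcommand{\Hz}{H^{Zar}_{\bullet}}
\newcommand{\SHe}{SH^{eu}}
\newcommand{\SHz}{SH^{Zar}}
\newcommand{\Si}{\Sigma^{\infty}_T}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Open subsets of affine spaces\\ and stable motivic homotopy theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
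\maketitle

\begin{abstract}
It is proved that the stable motivic homotopy category of any quasi-compact
quasi-separated scheme $S$ can be built from the open subschemes of the affine
spaces $\Aff^n_S$ and the {\it Zariski} topology. Neither general smooth schemes,
nor the Nisnevich topology, nor transfers are needed. Thus a homotopy invariant
$T$-stable theory on open subsets of affine spaces, having Mayer--Vietoris
sequences, extends uniquely to a motivic spectrum. In particular, the sphere
spectrum and $MGL$, when formed in the Zariski topology, satisfy \'etale excision
automatically.

The choice of schemes matters. Over a field, homotopy invariant $T$-stable Zariski
theories on all smooth varieties have exact Cousin complexes on locally retract
rational varieties. On each variety which is not geometrically unirational, some
such theory violates the Gersten conjecture.
\end{abstract}

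\section{Main results}\label{Main}

For a quasi-compact quasi-separated scheme $S$ let $Sm/S$ be the category of smooth
finitely presented $S$-schemes. Let $Eu/S$ be its full subcategory of
quasi-compact open subschemes of the affine spaces $\Aff^n_S$, $n\geq 0$. We call
them {\it Euclidean} $S$-schemes. Take the $\Aff^1$-invariant Zariski sheaves of
pointed spaces on $Eu/S$ and invert $T=\Aff^1/(\Aff^1-0)$. Denote the resulting
$\infty$-category by $\SHe(S)$. Our principal result compares it with the stable
motivic homotopy category $SH(S)$.

\begin{thm}\label{ThmEquiv}
For every quasi-compact quasi-separated scheme $S$ the inclusion
$Eu/S\subset Sm/S$ induces an equivalence of symmetric monoidal $\infty$-categories
$$\SHe(S)\xrightarrow{\ \sim\ } SH(S).$$
\end{thm}

This gives the following presentation of $SH(S)$. It should be compared with
Robalo's presentation \cite{R}, which uses all smooth schemes and all elementary
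distinguished squares.

\begin{cor}\label{CorUniv}
Let $\mathcal C$ be a pointed presentably symmetric monoidal $\infty$-category.
To give a colimit preserving symmetric monoidal functor $SH(S)\to\mathcal C$ is the
same as to give a symmetric monoidal functor $h:Eu/S\to\mathcal C$ such that
\begin{itemize}
\item[\rm(i)] $h(\emptyset)=0$, and $h(Y_1\cup Y_2)=h(Y_1)\sqcup_{h(Y_1\cap Y_2)}h(Y_2)$
for quasi-compact open $Y_1,Y_2\subset\Aff^n_S$;
\item[\rm(ii)] $h(\Aff^1_S)\to h(S)$ is an equivalence;
\item[\rm(iii)] the cofibre of $h(\Aff^1_S-0)\to h(\Aff^1_S)$ is invertible.
\end{itemize}
\end{cor}

Theorem \ref{ThmEquiv} is deduced from a more precise statement. Let $\SHz(S)$ be
defined in the same way as $\SHe(S)$, but starting from $Sm/S$. It contains $SH(S)$
as the full subcategory of spectra satisfying Nisnevich descent.

\begin{thm}\label{ThmImage}
Let $S$ be noetherian of finite Krull dimension. The canonical functor
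$a:\SHe(S)\to\SHz(S)$ is fully faithful, and its essential image is $SH(S)$. So an
object of $\SHz(S)$ satisfies Nisnevich descent if and only if it lies in the
localizing subcategory generated by the spectra $\Sigma^m_T\Si Y_+$ with
$Y\in Eu/S$ and $m\in\mathbb Z$.
\end{thm}

Call $X\in Sm/S$ {\it locally retract rational} if it is covered by open subschemes
which are retracts, over $S$, of Euclidean $S$-schemes.

\begin{cor}\label{CorSphere}
Let $S$ be as in Theorem \ref{ThmImage}. The following objects, formed in
$\SHz(S)$, satisfy Nisnevich descent: the sphere spectrum, the spectrum $MGL$, and
the spectra $\Si X_+$ with $X$ locally retract rational. Hence on every smooth
$S$-scheme they represent the same cohomology groups as their Nisnevich counterparts.
\end{cor}

Our starting point is Panin's paper \cite{P}. There the exactness of the Cousin
complex over an arbitrary field is derived from the axioms of \cite{PS}:
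localization, homotopy invariance and \'etale excision. The last axiom is applied
to a square produced by means of nice triples. Theorem \ref{ThmImage} says exactly
which $T$-stable Zariski theories satisfy that axiom. The next result shows what
remains of the Gersten conjecture for the other ones. For $E\in\SHz(k)$ we write
$E^n(X)=\Hom(\Si X_+,E[n])$, and we extend this to semi-local schemes by taking
colimits.

\begin{thm}\label{ThmCousin}
Let $k$ be a field and let $X$ be a smooth geometrically irreducible $k$-variety.
\begin{itemize}
\item[\rm(i)] Suppose that $X$ is affine and locally retract rational, and let $U$
be the semi-local scheme of finitely many closed points of $X$. Then the Cousin
complex of $U$ is exact for every $E\in\SHz(k)$.
\item[\rm(ii)] Suppose that $X_{k(X)}$ is not unirational over $k(X)$; this is so
if $X_{\bar k}$ is not unirational. Then $X$ has a dense open subset $X^0$ such that
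for each closed point $x\in X^0$ there is an $E\in\SHz(k)$ for which
$E^0(\mathcal O_{X,x})\to E^0(k(X))$ is not injective.
\item[\rm(iii)] Suppose that $k$ is infinite and that $\Si X_+\in\SHz(k)$ satisfies
Nisnevich descent. Then $X(K)$ consists of exactly one $R$-equivalence class, for
every field extension $K/k$.
\end{itemize}
In particular $\SHz(k)\neq SH(k)$ for every field $k$.
\end{thm}

The closest earlier results concern presheaves with transfers. Voevodsky \cite{V}
proved that the Zariski and Nisnevich cohomology of a homotopy invariant presheaf
with transfers agree over a perfect field. Druzhinin and Sosnilo \cite{DS} showed
that for group-like framed motivic spaces over a field the Zariski topology
suffices; over a general base they use a finer topology. Without transfers, Asok,
Hoyois and Wendt \cite{AHW} showed that the Zariski localization suffices for
certain classifying spaces and homogeneous spaces, over bases for which the
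relevant form of the Bass--Quillen conjecture holds. In Theorem \ref{ThmEquiv} no
transfers are given and the base is arbitrary.

The proof has two parts. The gluing theorem of Morel and Voevodsky needs the
Nisnevich topology in order to lift sections of smooth schemes from a closed
subscheme. {\it Sections of Euclidean schemes lift Zariski locally}, so their
argument gives a gluing theorem for $\SHe$. That theorem lets us replace an \'etale
scheme $W=\{P_1=\dots=P_n=0\}\subset\Aff^n_X$ by $\Aff^n_X$ with supports in $W$.
The equations $P_i$ then define a trace map, as they do in Voevodsky's framed
correspondences \cite{GP}. An argument with the diagonal, of the kind used for
duality in \cite{Ay} and \cite{H1}, shows that this trace is the counit of an
adjunction. \'Etale excision follows.

Section \ref{Euclid} sets up the categories. The gluing theorem is proved in
Section \ref{Gluing}, and \'etale excision in Section \ref{Trace}. Theorems
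\ref{ThmEquiv} and \ref{ThmImage} and their corollaries are proved in Section
\ref{Proofs}. Theorem \ref{ThmCousin} is proved in Section \ref{Cousin}, apart from
a geometric lemma which is treated in the Appendix.

\section{Euclidean schemes}\label{Euclid}

Unless the contrary is stated, base schemes are noetherian of finite Krull
dimension. We work with $\infty$-categories. We write $\Map$ for mapping spectra and
$\Hom$ for morphisms in the homotopy category.

Euclidean schemes are stable under products, base change and passage to open
subschemes. If $Y\in Eu/S$ and $Y'\in Eu/Y$, then $Y'\in Eu/S$.

\begin{defn}
Let $\He(S)$ be the category of presheaves $F$ of pointed spaces on $Eu/S$ such that
\begin{itemize}
\item[\rm(a)] $F(\emptyset)=*$, and
$F(Y_1\cup Y_2)=F(Y_1)\times_{F(Y_1\cap Y_2)}F(Y_2)$ for open
$Y_1,Y_2\subset\Aff^n_S$;
\item[\rm(b)] $F(Y)\to F(\Aff^1\times Y)$ is an equivalence for each $Y$.
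\end{itemize}
Let $\SHe(S)=\He(S)[T^{-1}]$ be the presentably symmetric monoidal category obtained
by inverting $T$ (see \cite[Sect.~2]{R}). Starting from $Sm/S$ we get $\Hz(S)$ and
$\SHz(S)$.
\end{defn}

Since $T\simeq S^1\wedge\mathbb G_m$, the categories $\SHe(S)$ and $\SHz(S)$ are
stable. One has $T^n\simeq\Aff^n/(\Aff^n-0)$ in them. In both unstable settings the
localization functor $L_{mot}$ from presheaves is obtained by applying alternately,
countably many times, the Zariski sheafification and the singular functor $\Sing$.
A map inverted by $L_{mot}$ is called a {\it motivic equivalence}. Equivalences of
Zariski sheaves are detected on stalks \cite{BG}.

Any morphism $g:S'\to S$ induces colimit preserving symmetric monoidal functors
$g^*$, given on schemes by base change. The inclusion $Eu/S\subset Sm/S$ induces a
colimit preserving symmetric monoidal functor $a:\SHe(S)\to\SHz(S)$ which commutes
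with all $g^*$.

\begin{prop}\label{Formal}
\begin{itemize}
\item[\rm(i)] For $p:Y\to S$ in $Eu/S$ the functor $p^*:\SHe(S)\to\SHe(Y)$ has a
left adjoint $p_\#$. It commutes with arbitrary base change and satisfies the
projection formula $p_\#(M\otimes p^*E)\simeq p_\#M\otimes E$. The same holds in
$\SHz$ for every $p$ in $Sm/S$.
\item[\rm(ii)] The functor $a$ is fully faithful. Its right adjoint $r$ preserves
colimits, and $r(\Si F)=\Si(F|_{Eu/S})$ for every pointed presheaf $F$ on $Sm/S$.
\end{itemize}
\end{prop}

\begin{proof}
(i) The forgetful functor $Eu/Y\to Eu/S$ is left adjoint to base change. Both
functors preserve open coverings, intersections of open subschemes and products
with $\Aff^1$. So they induce an adjunction $(p_\#,p^*)$ on $\He$. The base change
and projection formulas hold on representable objects, hence on all objects. Thus
we have an adjunction of presentable $\He(S)$-modules. Apply
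$-\otimes_{\He(S)}\SHe(S)$ to it. The proof for $\SHz$ is identical.

(ii) Restriction of presheaves from $Sm/S$ to $Eu/S$ preserves colimits and smash
products. It commutes with $\Sing$ and with the Zariski sheafification, because
$Eu/S$ is closed under products with $\Aff^1$ and under passage to open subschemes.
So it commutes with $L_{mot}$. Hence the right adjoint of $\He(S)\to\Hz(S)$, which
is the restriction, preserves colimits and is symmetric monoidal. The unit of the
adjunction is an equivalence on representable objects, since $Eu/S$ is a full
subcategory. So it is an equivalence on all objects. Apply
$-\otimes_{\He(S)}\SHe(S)$ again.
\end{proof}

\begin{rem}\label{Kunneth}
Let $p_1,p_2:Y\times_SY\to Y$ be the projections and $q=pp_1=pp_2$. The formulas of
(i), applied to $p_1$ or to $p_2$, give two equivalences
$$q_\#(p_1^*M\otimes p_2^*N)\simeq p_\#M\otimes p_\#N.$$
They coincide. Indeed, each is adjoint to the tensor product of the pull-backs of
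the units $M\to p^*p_\#M$ and $N\to p^*p_\#N$.
\end{rem}

\begin{notation}\label{Supports}
For a closed subscheme $Z\subset S$ put $e_Z=S/(S-Z)$. We regard it as an object of
$\He(S)$ or of $\SHe(S)$. Its formation commutes with base change. An object
$M\in\SHe(S)$ is {\it supported on $Z$} if its restriction to $S-Z$ is zero. By the
projection formula this means that $M\to e_Z\otimes M$ is an equivalence. Such
objects form a full subcategory $\SHe_Z(S)$. If $Z=Z_0\sqcup Z_1$, then the
Mayer--Vietoris property gives $e_Z=e_{Z_0}\oplus e_{Z_1}$. So each
$M\in\SHe_Z(S)$ has a natural direct summand $e_{Z_0}\otimes M$. We call it the
{\it $Z_0$-part} of $M$.
\end{notation}

\section{A gluing theorem in the Zariski topology}\label{Gluing}

The proof below follows the pattern of \cite[Thm.~3.2.21]{MV}; see also
\cite[Sect.~4]{H2}.

\begin{thm}\label{ThmGluing}
Let $i:Z\to S$ be a closed embedding. Then $i^*$ restricts to an equivalence
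$\SHe_Z(S)\to\SHe(Z)$.
\end{thm}

\begin{proof}
Put $U=S-Z$, and write $Y_Z=Y\times_SZ$. We use pointed presheaves whose value on
$\emptyset$ is a point. The right adjoint of $i^*:\He(S)\to\He(Z)$ is given by
$(i_*F)(Y)=F(Y_Z)$. The same formula defines $i_*$ on presheaves.

Step (i). {\it The functor $i_*$ commutes with $L_{mot}$.} Let $Y\in Eu/S$ and
$y\in Y$. If $y\in Y_Z$, the stalk of $i_*F$ at $y$ is the stalk of $F$ at $y$.
Otherwise it is a point. So $i_*$ preserves stalkwise equivalences. It also takes
sheaves to sheaves, so it commutes with sheafification. Clearly it commutes with
$\Sing$ and with colimits of pointed presheaves. The claim follows. As a consequence
$i_*:\He(Z)\to\He(S)$ preserves colimits.

Step (ii). {\it For $F\in\He(S)$ the map $e_Z\wedge F\to i_*i^*F$, adjoint to
$i^*(e_Z\wedge F)\simeq i^*F$, is an equivalence.} By Step (i) we may assume that
$F=X_+$ with $X$ open in $\Aff^n_S$. Define three presheaves of sets on $Eu/S$. If
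$Y_Z=\emptyset$, the value of each on $Y$ is a point. If $Y_Z\neq\emptyset$, put
\begin{align*}
F_1(Y)&=\Hom_S(Y,X),\\
F_2(Y)&=\{\varphi\in\Hom_S(Y,\Aff^n_S)\mid\varphi(Y_Z)\subset X\},\\
F_3(Y)&=\Hom_S(Y_Z,X).
\end{align*}
Each of them contains the presheaf represented by $U$. We have
$e_Z\wedge X_+=F_1/U$. By Step (i) we have $i_*i^*(X_+)=L_{mot}(F_3/U)$. So it is
enough to show that the evident maps $F_1\to F_2\to F_3$ are motivic equivalences.

The first map is bijective on stalks. Indeed, any $\varphi\in F_2(Y)$ takes a
Zariski neighborhood of $Y_Z$ into $X$.

To treat the second map, write $F_3$ as a colimit of representable presheaves.
Colimits of presheaves are stable under pull-back. So it suffices to show, for each
$t\in F_3(Y)$, that $\Phi=F_2\times_{F_3}Y\to Y$ is a motivic equivalence. A section
of $\Phi$ over $Y'\to Y$ with $Y'_Z\neq\emptyset$ is a morphism
$\varphi:Y'\to\Aff^n_S$ which agrees with $t$ on $Y'_Z$. Suppose first that
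$t:Y_Z\to X$ extends to a morphism $\tilde t:Y\to\Aff^n_S$. Then $\tilde t$ is a
section of $\Phi\to Y$, and
$$(s,\varphi)\mapsto s\varphi+(1-s)\tilde t$$
is an $\Aff^1$-homotopy contracting $\Phi$ onto that section. In general choose a
finite affine open covering of $Y$. Then $t$ extends over each member of the
covering, and therefore over each intersection of members. Up to a stalkwise
equivalence, $\Phi\to Y$ is the colimit of its restrictions to these intersections.
This proves the claim.

Step (iii). {\it The functor $i_*:\He(Z)\to\He(S)$ is fully faithful.} It is
conservative, because every open subset of $\Aff^n_Z$ is the trace of an open subset
of $\Aff^n_S$. For $G\in\He(Z)$ the presheaf $U_+\wedge i_*G$ is a point. By Step
(ii) the unit $i_*G\to i_*i^*i_*G$ is an equivalence. So $i_*$ inverts the counit
$i^*i_*G\to G$, and the counit is an equivalence.

Step (iv). By Steps (ii) and (iii), $e_Z$ is an idempotent algebra in $\He(S)$, and
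$i^*$ identifies $\He(Z)$ with the category of $e_Z$-modules. Hence
$$\SHe(Z)=\He(Z)\otimes_{\He(S)}\SHe(S)$$
is the category of $e_Z$-modules in $\SHe(S)$. This category is $\SHe_Z(S)$.
\end{proof}

\section{A trace map and \'etale excision}\label{Trace}

\begin{constr}\label{Constr}
Let $X$ be a base scheme and $P_1,\dots,P_n\in\mathcal O(X)[x_1,\dots,x_n]$. Put
$A=\Aff^n_X$ and let $p:A\to X$ be the projection. Let $W\subset A$ be the closed
subscheme $\{P_1=\dots=P_n=0\}$. Assume that $\det(\partial P_i/\partial x_j)$ is
invertible on $W$. Then $f=p|_W:W\to X$ is \'etale. The morphism
$P=(P_1,\dots,P_n)$ induces a map in $\SHe(X)$
$$\tau:\ p_\#e_W=A/(A-W)\longrightarrow\Aff^n_X/(\Aff^n_X-0)=T^n.$$
For a morphism $X'\to X$ we denote the pull-back of $\tau$ by $\tau_{X'}$. It is
given by the same construction over $X'$.
\end{constr}

\begin{lem}\label{Section}
Let $W'\subset W\times_XX'$ be an open and closed subscheme which maps
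isomorphically onto $X'$. Then the restriction of $\tau_{X'}$ to the direct summand
$\Aff^n_{X'}/(\Aff^n_{X'}-W')$ is an equivalence.
\end{lem}

\begin{proof}
We may assume that $X'=X$ and, after a translation, that $W'$ is the zero section.
Then $P(0)=0$. So $Q(x,t)=t^{-1}P(tx)$ is an $n$-tuple of polynomials. Its Jacobian
with respect to $x$, evaluated at $x=0$, is that of $P$, and it is invertible. Hence
the scheme $\{Q=0\}\subset\Aff^n_X\times\Aff^1$ is \'etale over $X\times\Aff^1$
along the section $0\times\Aff^1$. So this section is open and closed in it. Let
$V\subset\Aff^{n+1}_X$ be the complement of the remaining part of $\{Q=0\}$. We get
maps
$$T^n\wedge\Aff^1_+\xleftarrow{\ \sim\ }V/(V-0\times\Aff^1)\xrightarrow{\ Q\ }T^n,$$
the first being an equivalence by Zariski excision. At $t=1$ they give the map in
question. At $t=0$ they give the map induced by the linear part of $P$, which is an
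automorphism of $T^n$.
\end{proof}

The scheme $W$ is usually not Euclidean over $X$, so Proposition \ref{Formal} does
not provide a left adjoint of $f^*$. We now construct one. Define functors
\begin{align*}
L&:\SHe_W(A)\to\SHe(X), & LM&=\Sigma_T^{-n}p_\#M,\\
R&:\SHe(X)\to\SHe_W(A), & RE&=e_W\otimes p^*E.
\end{align*}
The equivalence $\SHe_W(A)\simeq\SHe(W)$ of Theorem \ref{ThmGluing} identifies $R$
with $f^*$. The projection formula and $\tau$ give a natural map
$$\varepsilon_E:\ LRE=\Sigma_T^{-n}p_\#e_W\otimes E\longrightarrow E.$$

\begin{thm}\label{ThmAdj}
For all $M\in\SHe_W(A)$ and $E\in\SHe(X)$ the map
$$\Hom(M,RE)\to\Hom(LM,E),\qquad g\mapsto\varepsilon_E\circ Lg,$$
is bijective.
\end{thm}

\begin{proof}
Let $p_1,p_2:A\times_XA\to A$ be the projections and $q=pp_1=pp_2$. Let
$\Delta\subset W\times_XW$ be the diagonal. It is open and closed in $W\times_XW$,
since $f$ is \'etale and separated.

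Step (i). Let $M\in\SHe_W(A)$. The objects $p_1^*M\otimes p_2^*e_W$ and
$p_1^*e_W\otimes p_2^*M$ are supported on $W\times_XW$. Their $\Delta$-parts are
$e_\Delta\otimes p_1^*M$ and $e_\Delta\otimes p_2^*M$. The projection formula, base
change and $p^*\tau$ give natural maps
\begin{align*}
\alpha_M&:\ p_{1\#}(p_1^*M\otimes p_2^*e_W)=M\otimes p^*p_\#e_W\to\Sigma_T^nM,\\
\beta_M&:\ p_{2\#}(p_1^*e_W\otimes p_2^*M)=p^*p_\#e_W\otimes M\to\Sigma_T^nM.
\end{align*}
We claim that their restrictions to the summands coming from the $\Delta$-parts,
$$\alpha^\Delta_M:p_{1\#}(e_\Delta\otimes p_1^*M)\to\Sigma^n_TM,\qquad
\beta^\Delta_M:p_{2\#}(e_\Delta\otimes p_2^*M)\to\Sigma^n_TM,$$
are equivalences. The sources and targets are supported on $W$. By Theorem
\ref{ThmGluing} we may therefore check this after pulling back to $W$. There each of
the two maps becomes the tensor product of $M|_W$ with the restriction of $\tau_W$
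to the summand defined by the section $\Delta$ of $W\times_XW\to W$. So the claim
follows from Lemma \ref{Section}.

Step (ii). The morphisms $p_1$ and $p_2$ agree on $\Delta$. So
$e_\Delta\otimes p_1^*M$ and $e_\Delta\otimes p_2^*M$ are objects supported on
$\Delta$ with the same restriction to $\Delta$. Theorem \ref{ThmGluing}, applied to
$\Delta\subset A\times_XA$, gives a natural equivalence
$\sigma_M:e_\Delta\otimes p_1^*M\to e_\Delta\otimes p_2^*M$. By base change and the
projection formula,
\begin{equation}\label{RL}
RLM=\Sigma_T^{-n}e_W\otimes p^*p_\#M=\Sigma_T^{-n}p_{1\#}(p_1^*e_W\otimes p_2^*M).
\end{equation}
Using $(\alpha^\Delta_M)^{-1}$ and $\sigma_M$, define a natural map
$$\eta_M:\ M\simeq\Sigma_T^{-n}p_{1\#}(e_\Delta\otimes p_1^*M)\simeq
\Sigma_T^{-n}p_{1\#}(e_\Delta\otimes p_2^*M)\longrightarrow RLM.$$
Thus {\it $\eta_M$ is an equivalence onto the summand of {\rm(\ref{RL})} given by
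the $\Delta$-part}. Only this property and the naturality of $\eta$ are used below.

Step (iii). {\it The map $R\varepsilon_E\circ\eta_{RE}$ is an equivalence.} For
$M=RE$ we have
$$p_1^*e_W\otimes p_2^*M=p_1^*e_W\otimes p_2^*e_W\otimes q^*E=p_1^*M\otimes p_2^*e_W.$$
This identification respects the $\Delta$-parts, because they are natural summands.
It turns $R\varepsilon_E$ into $\Sigma_T^{-n}\alpha_M$, as both maps are obtained by
tensoring $\Sigma_T^{-n}p^*\tau$ with $e_W\otimes p^*E$. So our composite is an
equivalence followed by $\Sigma_T^{-n}\alpha^\Delta_M$.

Step (iv). {\it The map $\varepsilon_{LM}\circ L\eta_M$ is an equivalence.} By
(\ref{RL}) we have
$$LRLM=\Sigma_T^{-2n}q_\#(p_1^*e_W\otimes p_2^*M)
=\Sigma_T^{-2n}p_\#p_{2\#}(p_1^*e_W\otimes p_2^*M).$$
This identification turns $\varepsilon_{LM}$ into $\Sigma_T^{-2n}p_\#\beta_M$.
Indeed, by Remark \ref{Kunneth} both maps are the $2n$-fold $T$-desuspension of
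$\tau\otimes\id$ on $p_\#e_W\otimes p_\#M$. The map $L\eta_M$ is an equivalence onto
the summand $\Sigma_T^{-2n}q_\#(e_\Delta\otimes p_2^*M)$. So our composite is an
equivalence followed by $\Sigma_T^{-2n}p_\#\beta_M^\Delta$.

Step (v). Let $\lambda$ be the map in the statement. Define a map in the opposite
direction by $\mu(h)=Rh\circ\eta_M$. By naturality,
$$\mu\lambda(g)=(R\varepsilon_E\circ\eta_{RE})\circ g,\qquad
\lambda\mu(h)=h\circ(\varepsilon_{LM}\circ L\eta_M).$$
By Steps (iii) and (iv) both composites are bijective. Hence so is $\lambda$.
\end{proof}

\begin{cor}\label{Excision}
Let $f:W\to X$ be as in Construction \ref{Constr}. Let $Z\subset X$ be a closed
subscheme such that $W_Z\to Z$ is an isomorphism. Then for each $E\in\SHe(X)$ the map
$$f^*:\Map_{\SHe(X)}(e_Z,E)\to\Map_{\SHe(W)}(e_{W_Z},f^*E)$$
is an equivalence.
\end{cor}

\begin{proof}
As $E$ may be shifted, it suffices to show that $R:\Hom(e_Z,E)\to\Hom(Re_Z,RE)$ is
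bijective. Its composite with the bijection of Theorem \ref{ThmAdj} is
$g\mapsto g\circ\varepsilon_{e_Z}$. The map
$\varepsilon_{e_Z}=\Sigma_T^{-n}\tau\otimes e_Z$ is a map between objects supported
on $Z$. Its restriction to $Z$ is $\Sigma_T^{-n}\tau_Z$, which is an equivalence by
Lemma \ref{Section}. By Theorem \ref{ThmGluing}, $\varepsilon_{e_Z}$ is an
equivalence.
\end{proof}

\section{Proof of Theorems \ref{ThmEquiv} and \ref{ThmImage}}\label{Proofs}

We use three known facts.
\begin{itemize}
\item[(A)] Each \'etale morphism of affine schemes has a presentation as in
Construction \ref{Constr} \cite[Tag 00U9]{St}.
\item[(B)] A presheaf $F$ on $Sm/S$ with $F(\emptyset)=*$ satisfies Nisnevich descent
if and only if it takes elementary distinguished squares to cartesian squares
\cite[Sect.~3.1]{MV}.
\item[(C)] For a closed embedding $X\subset Y$ in $Sm/S$ with trivial normal bundle
of rank $n$ one has $Y/(Y-X)\simeq T^n\wedge X_+$ in $SH(S)$ \cite[Thm.~3.2.23]{MV}.
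\end{itemize}

\begin{proof}[Proof of Theorem \ref{ThmImage}]
The functor $a$ is fully faithful by Proposition \ref{Formal}.

Step (i). {\it For $E_0\in\SHe(S)$ the spectrum $E=aE_0$ lies in $SH(S)$.} For
$g:X\to S$ in $Sm/S$ and a closed subset $Z\subset X$ put
$E_Z(X)=\Map(\Si X/(X-Z),E)$. By Proposition \ref{Formal}(i), and by Proposition
\ref{Formal}(ii) applied over the base $X$, we have
\begin{equation}\label{Compare}
E_Z(X)=\Map_{\SHz(X)}(ae_Z,\,ag^*E_0)=\Map_{\SHe(X)}(e_Z,\,g^*E_0).
\end{equation}
These identifications are compatible with pull-backs.

Let $f:W\to X$ be \'etale and an isomorphism over the reduced closed subscheme
$Z\subset X$. We identify $Z$ with $f^{-1}(Z)$. The image of $a$ is stable under
$\Sigma_T^{\pm1}$. So by (B) it is enough to prove that $E_Z(X)\to E_Z(W)$ is an
equivalence. For an open subset $Z'\subset Z$ let $\Psi(Z')$ be the fibre of
$E_{Z'}(X')\to E_{Z'}(W')$. Here $X'\subset X$ and $W'\subset f^{-1}(X')$ are any
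open subsets whose traces on $Z$ are equal to $Z'$. Since $E$ satisfies Zariski
descent, $\Psi(Z')$ does not depend on these choices, and $\Psi$ has the
Mayer--Vietoris property on $Z$.

Let $z\in Z$. Choose affine neighborhoods $X'\subset X$ and $W'\subset f^{-1}(X')$
of $z$. Replace $X'$ by a suitable principal open neighborhood of $z$, and $W'$ by
its preimage in $W'$. In this way we achieve that $X'$ and $W'$ have the same trace
$Z'$ on $Z$. By (A), Corollary \ref{Excision} applies to $W'\to X'$ and to its
restriction over any open subset of $X'$. By (\ref{Compare}), $\Psi$ vanishes on all
open subsets of $Z'$. Finitely many such sets $Z'$ cover $Z$. Induction on their
number gives $\Psi(Z)=0$.

Step (ii). {\it Every object of $SH(S)$ is in the image of $a$.} By Step (i) the
functor $a$ coincides with its composite with the Nisnevich localization
$\SHz(S)\to SH(S)$. So it is a fully faithful, colimit preserving, symmetric
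monoidal functor $\SHe(S)\to SH(S)$. Its image $\mathcal I$ is a localizing
subcategory of $SH(S)$, stable under $\Sigma_T^{\pm1}$. It remains to show that
$\mathcal I$ contains the suspension spectrum, formed in $SH(S)$, of each
$X\in Sm/S$.

Locally $X$ is affine and \'etale over $\Aff^d_{S'}$, with $S'$ affine open in $S$.
By (A) it is then closed in $\Aff^{d+n}_{S'}$ with trivial normal bundle. So $X$ has
a finite open covering such that each open subscheme $X'$ of a member of the covering
is closed in some $Y\in Eu/S$ with trivial normal bundle. By (C) we have
$\Si X'_+\simeq\Sigma_T^{-n}\Si Y/(Y-X')\in\mathcal I$. The Mayer--Vietoris property
gives $\Si X_+\in\mathcal I$.

The last assertion of the theorem holds because the objects $\Sigma_T^m\Si Y_+$ with
$Y\in Eu/S$ generate $\SHe(S)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmEquiv} and Corollary \ref{CorUniv}]
The category $\SHe(S)$ is obtained from $Eu/S$ by passing to presheaves, localizing,
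adding base points and inverting $T$. Each of these operations has a universal
property \cite[Sect.~2]{R}. So $\SHe(S)$ has the property stated in Corollary
\ref{CorUniv}, and the corollary follows from the theorem.

For $S$ noetherian of finite dimension the theorem is contained in Step (ii) above.
A general $S$ is the limit of a cofiltered system of schemes $S_\alpha$ of finite
type over $\mathbb Z$, with affine transition maps \cite[Thm.~C.9]{TT}. The category
$Eu/S$ is the colimit of the categories $Eu/S_\alpha$, and each Mayer--Vietoris
square comes from some $S_\alpha$. By the universal property, $\SHe(S)$ is the
colimit of the presentably symmetric monoidal categories $\SHe(S_\alpha)$. The same
holds for $SH$ \cite[App.~C]{H1}. The theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorSphere}]
The image of $a$ contains the sphere spectrum. It is closed under colimits, retracts
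and $\Sigma_T^{\pm1}$. An open subscheme of a retract of $Y\in Eu/S$ is a retract of
its own preimage in $Y$. So, by the Mayer--Vietoris property, the image of $a$
contains $\Si X_+$ for each locally retract rational $X$. This applies to vector
bundles over Grassmannians and to the complements of their zero sections. Hence the
image contains the corresponding Thom spaces. It therefore contains $MGL$, which is
a colimit of their $T$-desuspensions. Now apply Theorem \ref{ThmImage}.
\end{proof}

\begin{rem}
The invertibility of $T$ is used in the definition of the functor $L$. We do not know
whether the functor from $\He(S)$ to the pointed unstable category of Morel and
Voevodsky is fully faithful.
\end{rem}

\section{Cousin complexes of Zariski theories}\label{Cousin}

We recall \cite[Thm.~9.1]{P}. Let $A^*$ be a cohomology theory over a field $k$ in
the sense of \cite{PS}, for instance one represented by an object of $SH(k)$. Let $U$
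be the semi-local scheme of finitely many closed points on a smooth irreducible
affine $k$-variety of dimension $d$. Then the Cousin complex
$$0\to A^n(U)\to A^n(k(U))\to\bigoplus_{x\in U^{(1)}}A^{n+1}_x(U)\to\dots\to
\bigoplus_{x\in U^{(d)}}A_x^{n+d}(U)\to0$$
is exact. We also need the following lemma, which is proved in the Appendix.

\begin{lem}\label{Fibration}
Let $X$ be a smooth geometrically irreducible $k$-variety. Put $K=k(X)$ and let
$\eta\in X(K)$ be the generic point. Suppose that $X_K$ is not unirational over $K$.
Then there are a dense open $X^0\subset X$ and a dominant morphism $\pi:X^0\to B$ to
an integral $k$-variety of positive dimension with the following property. Let
$Y\in Eu/K$ and let $u:Y\to X^0$ be a $k$-morphism. If $\pi u(y)=\pi(\eta)$ in $B(K)$
for some $y\in Y(K)$, then $\pi u$ is the constant morphism with value $\pi(\eta)$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{ThmCousin}]
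{\it The assertion (i).} Put $E'=arE$. It lies in $SH(k)$ by Theorem \ref{ThmImage}.
The counit $E'\to E$ induces an equivalence on maps from any object of the image of
$a$. Each open subscheme of $X$ is locally retract rational, so by Corollary
\ref{CorSphere} its suspension spectrum is such an object. The Cousin complex of $U$
is built from the cohomology of pairs of open subschemes of $X$. So $E$ and $E'$ have
the same Cousin complex on $U$, and \cite[Thm.~9.1]{P} applies to $E'$.

{\it The assertion (ii).} A dominant rational map $\Aff^N_K\dashrightarrow X_K$
specializes, at a general point of $X(\bar k)$, to a dominant rational map
$\Aff^N_{\bar k}\dashrightarrow X_{\bar k}$. This justifies the remark on
$X_{\bar k}$. Note also that $\dim X>0$, so the field $K$ is infinite.

Take $X^0$ and $\pi$ from Lemma \ref{Fibration}. For a closed point $x\in X^0$ put
$Z=\pi^{-1}(\pi(x))$. This is a proper closed subset of $X^0$. Put
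$$E=\Si X^0/(X^0-Z)\in\SHz(k).$$
The quotient map defines a class $c\in E^0(X^0)$ which vanishes on $X^0-Z$. We show
that $c|_V\neq0$ for each open neighborhood $V\subset X^0$ of $x$.

Let $F$ be the restriction to $Eu/V$ of the pull-back of the presheaf
$X^0/(X^0-Z)$. By Proposition \ref{Formal}(ii) the class $c|_V$ corresponds to the
map $\one\to\Si F$ in $\SHe(V)$ given by the inclusion $V\to X^0$. Let $Y\in Eu/V$ be
non-empty, with structure morphism $s:Y\to V$. Call a $k$-morphism $u:Y\to X^0$
{\it vertical} if $\pi u=\pi s$. The inclusion $V\to X^0$ is vertical.

Let $\varphi:Y'\to Y$ be a morphism in $Eu/V$ with $Y'$ non-empty. If $u$ is
vertical, then so is $u\varphi$. Conversely, suppose that $u\varphi$ is vertical.
The generic fibre $Y'_K$ has a $K$-point, because $K$ is infinite. Its image
$y\in Y_K(K)$ satisfies $\pi u(y)=\pi(\eta)$. By Lemma \ref{Fibration}, $\pi u$ and
$\pi s$ agree on $Y_K$. Since $Y$ is integral, they agree on $Y$. So $u$ is vertical.

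A vertical $u$ lands in $X^0-Z$ if and only if $s$ lands in $V-Z$. Hence there is a
map of pointed presheaves on $Eu/V$
$$F\to V/(V-Z),$$
which takes each vertical $u$ to $s$ and every other $u$ to the base point. It
carries $c|_V$ to the canonical map $\one\to e_{Z\cap V}$. The pull-back of the
latter map to the point $x$ is the identity of the sphere spectrum in
$\SHe(k(x))\simeq SH(k(x))$, and this is not zero. Thus $c|_V\neq 0$.

{\it The assertion (iii).} By Theorem \ref{ThmImage} the spectrum $\Si X_+$ is in the
image of $a$. Since $a$ commutes with base change, the same holds for $X_K$. So we
may assume that $K=k$. Let $F$ be the restriction of $X_+$ to $Eu/k$. The counit
$a\Si F\to\Si X_+$ is an equivalence.

Each non-empty $Y\in Eu/k$ has a $k$-point. If $X(k)$ were empty, $F$ would be a
point and $\Si X_+$ would be zero. This is impossible, since
$H^{0,0}(X,\mathbb Z)=\mathbb Z$.

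Let $C\subset X(k)$ be an $R$-equivalence class. Any two $k$-points of a Euclidean
$k$-scheme $Y$ lie on a line. So for $u:Y\to X$ the set $u(Y(k))$ is contained in one
class. Define $F\to S^0$ by sending $u$ to the non-base point exactly when that class
is $C$. Applying $a\Si$, we get a map $\Si X_+\to\one$ in $SH(k)$. Its restriction to
a point of $C$ is the identity. Its restriction to any other $k$-point is zero. Its
image in $H^{0,0}(X,\mathbb Z)$ is a locally constant function on $X$, equal to $1$
on $C$ and to $0$ on $X(k)-C$. Since $X$ is connected, $C=X(k)$.

Finally, apply (ii) to an elliptic curve over $k$. By \cite[Thm.~9.1]{P} the resulting
spectrum $E$ does not lie in $SH(k)$.
\end{proof}

\begin{rem}
For a smooth proper variety over an infinite field, the conclusion of (iii) is
$\Aff^1$-connectedness \cite{AM}. So Nisnevich descent for the Zariski suspension
spectrum lies between local retract rationality and $\Aff^1$-connectedness. Asok and
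Morel asked whether $\Aff^1$-connectedness implies retract rationality
\cite[Rem.~2.3.11]{AM}; see \cite{Sa} for the case of simply connected semisimple
groups. That question is not settled here.
\end{rem}

\section{Appendix: proof of Lemma \ref{Fibration}}

\begin{proof}[Proof of Lemma \ref{Fibration}]
We may assume that $X$ is affine. Let $\bar X$ be a projective closure of $X$. By a
{\it family} we mean a rational map $h:\Aff^N_K\dashrightarrow X$ over $k$ which is
dominant as a map to $X$. For example, $\eta$ is a family with $N=0$. A family
induces a rational $K$-map $\Aff^N_K\dashrightarrow\bar X_K$. Let
$I(h)\subset\bar X_K$ be the closure of its image. It is geometrically integral. By
hypothesis $\dim I(h)<\dim X$. Choose a family $h$ for which $e=\dim I(h)$ is maximal.

Step (i). Regard $h$ as a morphism $D\to X$, with $D$ open in $X\times\Aff^N$. Let
$\Gamma\subset X\times\bar X$ be the closure of the image of $(pr_X,h)$. Its generic
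fibre over $X$ is $\Gamma_\eta=I(h)$. The image of $D$ contains a dense open subset
$\Gamma'$ of $\Gamma$. Choose a dense open $X^0\subset X$ such that
\begin{itemize}
\item[\rm(a)] $\Gamma$ is flat over $X^0$, with geometrically integral fibres of
dimension $e$;
\item[\rm(b)] $\Gamma'$ meets each of these fibres.
\end{itemize}
Then for every field-valued point $x$ of $X^0$ the rational map $h(x,-)$ is defined,
and its image is dense in $\Gamma_x$.

By (a) the scheme $\Gamma$ defines a morphism $\pi$ from $X^0$ to the Hilbert scheme
of $\bar X$. Let $B$ be the reduced closure of its image. Let
$G\subset\bar X_{k(B)}$ be the subscheme corresponding to the generic point of $B$.
The scheme $\Gamma_\eta$ is a base change of $G$, and it dominates $\bar X$ because
$h$ is a family. So $G$ dominates $\bar X$. Therefore $\dim B\geq\dim X-e>0$.

Step (ii). Let $Y\subset\Aff^m_K$, $u$ and $y$ be as in the lemma. Let $K'$ be the
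function field of $Y$, and let $x\in X^0(K')$ be the value of $u$ at the generic
point of $Y$. That point specializes to $y$, and $\pi u$ takes $y$ to the generic
point of $B$. So $\pi(x):\Spec K'\to B$ also has the generic point as its image.
Hence $\Gamma_x$ is a base change of $G$, and it dominates $\bar X$.

Consider the rational map
$$h':\Aff^{m+N}_K\dashrightarrow X,\qquad h'(t,s)=h(u(t),s).$$
Over the generic point of $\Aff^m_K$ it is the map $h(x,-)$, whose image is dense in
$\Gamma_x$. So $h'$ is a family and $\Gamma_x\subset I(h')_{K'}$. By the maximality
of $e$ we have $\dim I(h')\leq e=\dim\Gamma_x$. Both schemes are integral, so
$\Gamma_x=I(h')_{K'}$. Thus $\pi(x)$ comes from the $K$-point $[I(h')]$ of the Hilbert
scheme. Since $Y$ is integral and the Hilbert scheme is separated, $\pi u$ is constant
with value $[I(h')]$. Evaluating at $y$ shows that this value is $\pi(\eta)$.
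\end{proof}

\end{document}
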